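# Muckenhoupt Theory for Discrete Polynomial Hilbert Transforms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an integer polynomial $P$, consider
$$Hf(x)=\sum_{t\neq0}\frac{f(x-P(t))}{t}$$
and Bourgain's maximal function along $P$. We show that both are bounded on $\ell^p(u)$ as soon as the individual averages along $P$ are uniformly bounded on $\ell^p(u^s)$ for some $s>1$. For the maximal function, and for $H$ in odd degree, the condition with $s=1$ is necessary. For the cubes it is not sufficient. The weights of these operators are thus characterized up to an arbitrarily small power, which cannot be removed. The same result holds for two weights.

## 1. Introduction

This paper proves the arithmetic counterpart of the theorems of Muckenhoupt [Mu] and Hunt, Muckenhoupt and Wheeden [HMW]. Those theorems say that the maximal function and the Hilbert transform are bounded on $L^p(u)$ exactly when the single averages over intervals are uniformly bounded there.

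Fix $P\in\mathbb Z[t]$ of degree $d\ge2$. For finitely supported $f$ on $\mathbb Z$, let
$$\mathcal A_Nf(x)=\frac1{2N}\sum_{0<|t|\le N}f(x-P(t)),\qquad Mf=\sup_N\mathcal A_N|f|,\qquad H^*f(x)=\sup_N\Big|\sum_{0<|t|\le N}\frac{f(x-P(t))}t\Big|.$$
Write $H$ for the untruncated sum and $\widetilde M$ for the maximal function along $-P$. A weight is a positive function on $\mathbb Z$. Here is our main result.

**Theorem 1.1.** *Let $1<p<\infty$ and $s>1$. Let $u,v$ be weights with*
$$\|\mathcal A_Nf\|_{\ell^p(u^s)}\le\|f\|_{\ell^p(v^s)}\qquad\text{for all }N\text{ and }f.$$
*Then, with $C$ depending only on $P$, $p$ and $s$,*
$$\|Mf\|_{\ell^p(u)}+\|H^*f\|_{\ell^p(u)}\le C\|f\|_{\ell^p(v)}.$$

The hypothesis involves one positive operator at a time. For a single weight, the theorem has a converse.

**Corollary 1.2.** *Let $1<p<\infty$ and let $u$ be a weight. If one of the following holds for some $s>1$, then each of them holds for some $s>1$.*

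1. *The averages $\mathcal A_N$ are uniformly bounded on $\ell^p(u^s)$.*
2. *$M$ is bounded on $\ell^p(u^s)$.*
3. *$u^s=v_1v_2^{1-p}$, where $\widetilde Mv_1\le Cv_1$ and $Mv_2\le Cv_2$.*
4. *(For odd $d$.) $H$ is bounded on $\ell^p(u^s)$.*

We also obtain inequalities for arbitrary weights, of the kind proved by Fefferman and Stein [FS] and Córdoba and Fefferman [CF].

**Corollary 1.3.** *For $1<p<\infty$, $s>1$ and every weight $u$,*
$$\sum(Mf+H^*f)^p\,u\le C\sum|f|^p\,(\widetilde Mu^s)^{1/s}.$$

As an example, for odd $d$ the operator $H$ is bounded on $\ell^p((1+|x|)^a)$ precisely when $-1/d<a<(p-1)/d$. So for cubes and $p=2$, the range $|a|<\frac12$ mentioned in [CKL] should be $|a|<\frac13$. At $a=\frac13$ the cubic averages are uniformly bounded, while $M$ and $H$ are unbounded. Thus Theorem 1.1 fails for $s=1$.

The unweighted theory is due to Bourgain [B] for $M$, to Ionescu and Wainger [IW] for $H$, and to Mirek, Stein and Trojan [MST] for $H^*$.

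**Theorem A.** *$M$ and $H^*$ are bounded on $\ell^p(\mathbb Z)$ for $1<p<\infty$.*

The first weighted inequalities were obtained by Culiuc, Kesler and Lacey [CKL], from a sparse bound for $P(t)=t^3$. Sparse bounds followed for more general Radon transforms [AHR], for the squares [HLY], and for prime squares [Mo]. They yield sufficient conditions of Muckenhoupt and reverse Hölder type, whose strength depends on the available $\ell^p$-improving exponents; see [HKLMY]. We know of no earlier result with a converse.

For continuous Radon transforms one can pass from one scale to all scales by weighted Littlewood–Paley theory and interpolation with change of measure, as in [DV]. The discrete substitutes for Littlewood–Paley projections, due to [IW], are not controlled by the positive averages $\mathcal A_N$, and we do not use them. Two-weight conditions with a power $s>1$ go back to Neugebauer [N].

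Our proof is a sparse decomposition in which arithmetic progressions replace intervals, and the dominating objects are polynomial averages. In §2 we reduce to an inequality for two sets and collect tools. In §3 we give the decomposition and prove the theorem from two lemmas. The first lemma is $\ell^2$ theory, proved in §4. The second, proved in §5, is the main point. Its difficulty is that $P$ omits residue classes. A polynomial average of a well distributed set can therefore vanish on small sets, where the weight may be large, and the domination has to hold there too.

We do not treat polynomial mappings into $\mathbb Z^k$, and we make no claim about sharp improving exponents.

## 2. Generalities

Constants may depend on $P$, $p$ and $\varepsilon$. By reflection, $P$ has positive leading coefficient. We write $e(x)=e^{2\pi ix}$, and $T$ denotes $M$ or $H^*$. For $E,F\subset\mathbb Z$, let $\|T:E\to F\|$ be the $\ell^p$ norm of $f\mapsto1_FT(1_Ef)$, and put
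$$[E,F]=\sup_N\|\mathcal A_N:E\to F\|.$$

**Theorem 2.1.** *For $0<\varepsilon<1$ and all sets $E,F$, we have $\|T:E\to F\|\lesssim[E,F]^{1-\varepsilon}$.*

In §§3–5 we prove the following form of it.

**Proposition 2.2.** *Let $0<\varepsilon<1$ and let $L$ be sufficiently large. For finite $E,F$ and $|f|\le1_E$,*
$$\sum_FTf\le e^{\varepsilon L}[E,F]\,|E|^{1/p}|F|^{1/p'}+e^{-L}(|E|+|F|).$$

*Proof of Theorem 2.1.* By Theorem A we may assume $[E,F]\le\tau$ with $\tau>0$ small. Let $E'\subset E$ and $F'\subset F$ have at most $2^k$ and $2^l$ elements, and let $|f|\le1_{E'}$. Theorem A, at exponents on either side of $p$, gives
$$\sum_{F'}Tf\lesssim2^{-c|k-l|}2^{k/p+l/p'}.$$
When $2^{-c|k-l|}\ge\tau$, use Proposition 2.2 instead, with $L=(1+1/c)\log(1/\tau)$ and a smaller $\varepsilon$. Together the two bounds give the factor $\tau^{1-\varepsilon}2^{-c'|k-l|}$ in place of $2^{-c|k-l|}$. Now split a general function and a dual function into the dyadic blocks of their decreasing rearrangements, and sum. ∎

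*Proof of Theorem 1.1.* Let $E_k=\{2^k\le v<2^{k+1}\}$ and $F_l=\{2^l\le u<2^{l+1}\}$. Then $[E_k,F_l]\lesssim\min(1,2^{-s(l-k)/p})$. Choose $\varepsilon$ with $s(1-\varepsilon)>1$. By Theorem 2.1, $1_{F_l}T1_{E_k}$ has norm $O(2^{-c|l-k|})$ from $\ell^p(v)$ to $\ell^p(u)$. Sum by Young's inequality. ∎

*Proof of the corollaries.* Corollary 1.3 follows because $\sum|\mathcal A_Nf|^pu^s\le\sum|f|^p\widetilde Mu^s$.

In Corollary 1.2, (2) trivially implies (1). Theorem 1.1 shows that (1) implies (2) and (4) with any smaller $s$. By duality, (1) also bounds $\widetilde M$ on the dual weighted space, and the factorization algorithm of [CJR] then gives (3). Conversely, (3) gives $|\mathcal A_Nf|^p\lesssim v_2^{p-1}\mathcal A_N(|f|^pv_2^{1-p})$ by Hölder's inequality, and hence (1).

Assume (4). Let $N$ be large and let $f\ge0$ be supported in an interval of length $P(N)/4$. Where the left side below is nonzero, every term of $Hf$ is nonnegative, so
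$$\frac1{2N}\sum_{N<t\le2N}f(y-P(t))\le|Hf(y)|.$$
Summing over intervals shows that these averages are uniformly bounded, and the same holds for negative $t$. In particular, translation by $P(t)$ is bounded for each large $|t|$. These values have both signs, so the semigroup they generate is a group. By periodicity it contains all values of $P$. This covers the remaining $t$ and proves (1). ∎

We check the examples. Since $|\{t:|P(t)-x|\le y\}|\lesssim y^{1/d}$ for $y\ge1$, the weight $v=(1+|x|)^{-b}$ satisfies $Mv+\widetilde Mv\lesssim v$ for $0\le b<1/d$. This gives the stated range. Testing $H$ and its adjoint on $1_{\{0\}}$ shows that it is sharp.

For cubes, $p=2$ and $a=\frac13$, consider the part of $\mathcal A_N$ from $1+|x|\simeq X$ to $1+|y|\simeq Y$. Its weighted norm is $O((Y/X)^{1/6})$. If $Y\gg X$, this part vanishes unless $Y\lesssim N^3$. Each $x$ then has $O(Y^{1/3})$ neighbours and each $y$ has $O(1+XY^{-2/3})$, so the norm is
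$$O\big(N^{-1}Y^{1/3}(X^{-1/6}+(X/Y)^{1/3})\big).$$
Thus $\mathcal A_N$ is uniformly bounded. But $M1_{\{0\}}$ and $H1_{\{0\}}$ have infinite weighted norm.

Next come the real-variable tools. The first is Hunt's inequality [H]; see also [Bu].

**Theorem B.** *Let $H_1^*$ and $M_1$ be the classical maximal Hilbert transform and maximal function on $\mathbb R$. Then*
$$|\{H_1^*g>2\lambda,\ M_1g\le\lambda/\kappa\}|\lesssim e^{-c\kappa}|\{H_1^*g>\lambda\}|.$$

Take $\kappa=CL$, integrate over $\lambda>e^{-2L}$, and apply the result to step functions. For the classical operators on $\mathbb Z$ we get
$$\sum_FH_1^*g\lesssim L\sum_FM_1g+e^{-2L}(|F|+\|g\|_2^2).\tag{2.3}$$

Let $D_j=2^{dj}$. An interval $I=[aD_j,(a+1)D_j)$ with $a\in\mathbb Z$ is *dyadic of scale* $j(I)=j$. Let $\mathbb E_j$ average over these intervals. A *bump of scale $j$* is a function $k_j$ supported in $[-C_0D_j,C_0D_j]$ with $|k_j^{(l)}|\lesssim D_j^{-1-l}$ for $l\le2$. Here $C_0$ is a fixed integer.

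For bumps of integral one, a fixed integer $m_0$, and Hilbert space valued $g$,
$$\sum_j\|k_j*g-\mathbb E_jg\|_2^2+\sum_j\|\mathbb E_jg-\mathbb E_jg(\cdot-m_0D_j)\|_2^2\lesssim\|g\|_2^2.\tag{2.4}$$
This is standard [JSW]: both operators have norm $O(2^{-c|i-j|})$ on martingale differences of scale $i$.

**Lemma 2.5.** *Let $B$ be an interval of scales and let $I$ be dyadic of scale at least $\max B$. Let $\lambda_j$, $j\in B$, be an increasing sequence of positive measures on $I$, with $\lambda_j(I')\le|I'|$ whenever $j(I')=j$. If the $k_j$ are bumps of integral zero and $|f|\le1$, then $h=\sum_{j\in B}k_j*(f\lambda_j)$ satisfies*
$$\int|h|^m\le(Cm)^m|I|,\qquad m\ge1.$$

*Proof.* Put $b_i=\lambda_i-\lambda_{i-1}$, with $\lambda_{\min B-1}=0$, and $g_i=\mathbb E_i(fb_i)$. Then
$$\Big\|\sum g_i\Big\|_2^2\le2\sum_i\int\mathbb E_ib_i\cdot\mathbb E_i\lambda_i\le2|I|.$$
Both $\|k_j*(fb_i-g_i)\|_1$ for $i\le j$, and $\|k_j*g_i\|_1$ for $i>j$, are $O(2^{-|i-j|}\|b_i\|)$. So $h$ differs from $(\sum k_j)*\sum g_i$ by $O(|I|)$ in $L^1$. By Plancherel and the supports, $\|h\|_1\lesssim|I|$.

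On any interval of length comparable to $D_i$, the terms with $j>i$ have total oscillation $O(1)$. The bound just proved, applied locally, shows that the sum of the other terms has mean modulus $O(1)$ there. Thus $\|h\|_{BMO}\lesssim1$, and the John–Nirenberg inequality applies. ∎

Finally we need some analysis on product spaces. Let $w$ be a fixed integer and $\mathcal P$ a set of primes of size at most $e^{CL}$. Give $\Omega=\prod_{\mathfrak p\in\mathcal P}\mathbb Z/\mathfrak p^w\mathbb Z$ the uniform probability, and regard functions on $\Omega$ as periodic functions on $\mathbb Z$. *When we work on a progression, primes dividing its step are deleted from $\mathcal P$.*

For $\alpha\subset\mathcal P$, write $[\alpha]=\prod_{\mathfrak p\in\alpha}\mathfrak p^w$. Let $h^{=\alpha}$ be the part of $h$ made of characters that are nontrivial exactly in the coordinates $\alpha$. The degree of $h$ is the largest $|\alpha|$ with $h^{=\alpha}\ne0$. Put
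$$\Gamma(h)=\max_{\alpha}\max_{x_\alpha}\Big\|\sum_{\beta\supset\alpha}h^{=\beta}(x_\alpha,\cdot)\Big\|_2,$$
where $\alpha=\emptyset$ is allowed. We use the global hypercontractive inequality of Keller, Lifshitz and Marcus [KLM, Corollary 4.7], as stated in [GS, §2]. Taking there $r=1$ and noise rate $1/(5m)$ gives the following.

**Theorem C.** *If $h$ has degree at most $w$ and $m\ge2$, then $\|h\|_m\le(5m)^w\,\Gamma(h)$.*

From now on $m=2\lceil L\rceil$. The frequencies of $h^{m/2}$ have denominators at most $e^{CL^2}$. So the large sieve gives, for each progression $\Pi$ with at least $e^{L^3}$ terms,
$$\mathbb E_\Pi|h|^m\le2\|h\|_m^m.\tag{2.6}$$

For a finitely supported complex measure $\mu$ on $\mathbb Z$, set
$$\mu_\alpha(x)=[\alpha]\,\mu(x+[\alpha]\mathbb Z),\qquad\mu^{=\alpha}=\sum_{\beta\subset\alpha}(-1)^{|\alpha\setminus\beta|}\mu_\beta.$$
The next lemma is a crude variant of the arithmetic level-$d$ inequality of Green and Sawhney [GS], and the proof follows their induction.

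**Lemma 2.7.** *Let $k\le w$. Let $\mu$ be supported on a progression $\Pi$ with $|\Pi|\ge e^{(k+1)L^3}$. Suppose that $|\mu|\le e^{CL}/|\Pi|$ pointwise, and $|\mu|_\alpha\le1$ for $|\alpha|\le k$. Then*
$$\Big\|\sum_{|\alpha|\le k}c_\alpha\mu^{=\alpha}\Big\|_m\le L^{C'}\qquad\text{whenever }|c_\alpha|\le1.$$

*Proof.* The case $k=0$ is trivial. Call the sum $h$, and let $\mathcal E=\sum_{|\alpha|\le k}\|\mu^{=\alpha}\|_2^2$.

For $\alpha\ne\emptyset$, the function in the definition of $\Gamma(h)$ is a signed sum, over $\gamma\subset\alpha$, of expressions like $h$. These have degree at most $k-|\alpha|$ and are formed from the measures $[\gamma]\mu1_{x+[\gamma]\mathbb Z}$. By induction and Theorem C,
$$\|h\|_m\le L^C(1+\mathcal E^{1/2}).$$
When all $c_\alpha=1$, Hölder's inequality and (2.6) give $\mathcal E=\sum_x\overline{\mu(x)}h(x)\lesssim\|h\|_m$. Hence $\mathcal E\le L^{C}$. ∎

## 3. The Main Decomposition

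**The kernels.** Let $\phi\ge0$ be smooth and even, of integral one, and positive exactly on $1<|t|<8$. Let $\psi$ be smooth, odd and supported in $\frac32\le|t|\le7$. Write $\phi_j=2^{-j}\phi(2^{-j}\cdot)$, define $\psi_j$ likewise, and choose $\psi$ so that $\sum_j\psi_j(t)=1/t$. For $j\ge-3$ and dyadic $I$, set
$$S_jf(y)=\sum_t\phi_j(t)f(y-P(t)),\qquad T_jf(y)=\sum_t\psi_j(t)f(y-P(t)),\qquad S_If=S_{j(I)}(f1_I).$$
With $B$ ranging over finite intervals of scales,
$$|T_jf|\lesssim S_j|f|,\qquad Mf\simeq\sup_jS_j|f|,\qquad H^*f\lesssim Mf+\sup_B\Big|\sum_{j\in B}T_jf\Big|.$$
For large $j$, the images of $\phi_j\,dt$ and $\psi_j\,dt$ under $P$ have densities $\Phi_j$ and $\Psi_j$. These are bumps of scale $j$, with integrals $1$ and $0$.

**The scales.** Put $J=e^{\varepsilon L/3}$ and $j_0=\lceil J^2\rceil$. In Proposition 2.2, the scales below $j_0$ contribute
$$O\big(J^2[E,F]\,|E|^{1/p}|F|^{1/p'}\big).$$
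We call a quantity *negligible* if it is at most $L^Ce^{-2L}(|E|+|F|)$. The following lemma is proved in §4.

**Lemma 3.1.** *There is a power of two $n$, with $e^{2L}\le n\le e^{CL}$, for which the following hold.*

(a) *Given a finite set $E$, there is a finite family $\mathcal F$ of dyadic intervals of scales at least $j_0$, with $\sum_{\mathcal F}|I|\le n|E|$ and $\sum_{\mathcal F}1_I\le n$, such that*
$$\sum_F\sup_{j\ge j_0}S_j1_E\lesssim\sum_F\sup_{I\in\mathcal F}S_I1_E+\text{negligible}.$$

(b) *If $|f|\le1_E$, then*
$$\sum_F\sup_{B\subset(n,\infty)}\Big|\sum_{j\in B}T_jf\Big|\lesssim L\sum_FM1_E+\text{negligible}.$$

(c) *If $j\ge j_0$, $\Lambda\simeq L$ and $\mathbb E_j1_Z\le e^{-\Lambda}$, then $\|S_j1_Z\|_2\lesssim e^{-c\Lambda}|Z|^{1/2}$, with $0<c=c(P)<1$.*

Fix $\Lambda=C_1L$ with $e^{c\Lambda}\ge ne^{2L}$.

**The moduli.** Let $w$ be a large integer independent of $L$, such that $R=J^w\ge e^{30\Lambda}$ and Lemma 4.4 holds. Let $\mathcal P$ be the set of primes in $(J,R]$, and
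$$q_0=\prod_{\mathfrak p\le J}\mathfrak p^{\lceil\log_2R\rceil}.$$
A *modulus* is a number $q=q_0[\alpha]$ with $\alpha\subset\mathcal P$ and $|\alpha|\le L^2$. Each prime power exactly dividing $q$ is at least $R$, and $\log q\le J^{3/2}$.

**The stopping progressions.** The *density* of a set $Z$ on $I\cap(a+q\mathbb Z)$ means
$$q\,|Z\cap I\cap(a+q\mathbb Z)|/|I|.$$
Fix a finite set $Z$ and a top scale. We construct a forest of *nodes* $\nu$. Each node is a set $Z_\nu\subset Z$ contained in a progression $I_\nu\cap(a_\nu+q_\nu\mathbb Z)$, on which it has density $\rho_\nu$.

Let $j$ descend from the top scale to $j_0$. As long as the remaining part of $Z$ has density at least $e^{-\Lambda}$ on some $I\cap(a+q_0\mathbb Z)$ with $j(I)=j$, remove that portion and make it a root. Let $Z_{0,j}$ be what remains after scale $j$.

Within a node $\nu$, let $j$ descend from $j(I_\nu)$ to $j_0$. Consider the progressions $I\cap(a+q_\nu[\alpha]\mathbb Z)$ with $j(I)=j$, $|\alpha|\le2w$, and $[\alpha]$ coprime to $q_\nu$. As long as the remaining part of $Z_\nu$ has density greater than $2\rho_\nu$ on one of them, remove that portion and make it a child. Let $Z_{\nu,j}$ be what remains after scale $j$. These sets increase with $j$, and
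$$Z_{\nu,j}\text{ has density at most }2\rho_\nu\text{ on each of these progressions.}\tag{3.2}$$

Densities double in each generation and do not exceed $2$. So there are at most $2\Lambda$ generations, every step that occurs is a modulus, and
$$\sum_\nu1_{Z_\nu}\le2\Lambda1_Z,\qquad1_Z=1_{Z_{0,j}}+\sum_{\nu:\,j(I_\nu)\ge j}1_{Z_{\nu,j}}.\tag{3.3}$$

The next lemma is proved in §5. It says that, after a few points are deleted, the top scales of a node dominate all the lower ones.

**Lemma 3.4.** *There is $K=L^C$ with the following property. Let $\nu$ be a node and let $I\subset I_\nu$ be dyadic of scale $i\ge j_0$. Put*
$$Z_j=Z_{\nu,j}\cap I,\qquad\mathfrak m=\rho_\nu|I|/q_\nu,\qquad W=\sum_{|j-i|\le K}S_j1_{Z_i}.$$
*There is $X\subset Z_i$ with $|X|\le L^{-3}\mathfrak m$ such that*
$$\|(U-KW)_+\|_1\le e^{-\Lambda}\mathfrak m$$
*for every $|f|\le1$ vanishing on $X$. Here $U$ is either of*
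$$\sup_{I_1\in\mathcal F,\ I_1\subset I}\big|S_{I_1}(f1_{Z_{j(I_1)}})\big|,\qquad\sup_{B\subset[j_0,\min(i,n)]}\Big|\sum_{j\in B}T_j(f1_{Z_j})\Big|.$$

*Proof of Proposition 2.2 for $M$.* Take $\mathcal F$ from Lemma 3.1. For $Z\subset E$, build the forest starting at the largest scale in $\mathcal F$. Let $g(I)$ be the number of members of $\mathcal F$ strictly containing $I$.

For each node, split the integers in $[g(I_\nu),n)$ into blocks $[a2^l,(a+1)2^l)$ of distinct lengths. There are $O(L)$ possible values of $l$. Let $\mathcal C_{\nu,l}$ consist of the members $I\subset I_\nu$ of $\mathcal F$ for which $g(I)$ is the left endpoint of the block of length $2^l$, if there is such a block.

Apply Lemma 3.4 to all $\nu$, $l$ and $I\in\mathcal C_{\nu,l}$. Each $\mathcal C_{\nu,l}$ is a disjoint family, so by (3.3) the numbers $\mathfrak m$ sum to $O(L^2|Z|)$. Hence the union $X$ of the deleted sets has $|X|\le|Z|/2$. With $f=1_{Z\setminus X}$, the sum $\mathcal E$ of all the functions $(U-KW)_+$ has negligible $\ell^1$ norm.

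Let $Z(I,l)$ be the disjoint union of the sets $Z_{\nu,j(I)}\cap I$ over the nodes with $I\in\mathcal C_{\nu,l}$. For each $l$,
$$\sum_I|Z(I,l)|\le2\Lambda|Z|.$$
Given $I'\in\mathcal F$, let $I'_l$ be the member of $\mathcal F$ containing it with $g(I'_l)=2^l\lfloor g(I')/2^l\rfloor$. If $I'\subset I_\nu$, then $I'_l\in\mathcal C_{\nu,l}$ for some $l$. So (3.3) gives
$$S_{I'}1_{Z\setminus X}\le S_{I'}1_{Z_{0,j(I')}}+\mathcal E+K\sum_l\sum_{|k|\le K}S_{j(I'_l)+k}1_{Z(I'_l,l)}.$$
The first term, summed over all $I'$, has $\ell^1$ norm $O(e^{-\Lambda}n|E|)$, which is negligible. For fixed $k$ and $l$,
$$\sum_F\sup_I\big(S_{j(I)+k}1_{Z(I,l)}\big)^p\lesssim[E,F]^p\sum_I|Z(I,l)|\lesssim L[E,F]^p|E|.$$
Therefore
$$\sum_F\sup_{I\in\mathcal F}S_I1_{Z\setminus X}\le L^C[E,F]\,|E|^{1/p}|F|^{1/p'}+\text{negligible}.$$

Start with $Z=E$ and repeat with $X$ in place of $Z$, keeping $\mathcal F$ fixed. After $\lceil3\Lambda\rceil$ rounds at most $e^{-2\Lambda}|E|$ points remain. Each contributes $O(n)$ in $\ell^1$, so their total is negligible. Adding the small scales, we obtain
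$$\sum_FM1_E\lesssim J^2[E,F]\,|E|^{1/p}|F|^{1/p'}+\text{negligible}.\tag{3.5}$$
∎

*Proof of Proposition 2.2 for $H^*$.* By (3.5) and Lemma 3.1(b), only the scales $j_0\le j\le n$ remain. For $Z\subset E$, build the forest starting at scale $n$. The sets $Z_{0,j}$ contribute negligibly, by Lemma 3.1(c).

Apply Lemma 3.4 with $I=I_\nu$ for every node. Again the union $X$ of the deleted sets has $|X|\le|Z|/2$. Up to a negligible error,
$$\sum_F\sup_{B\subset[j_0,n]}\Big|\sum_{j\in B}T_j(f1_{Z\setminus X})\Big|\le K\sum_\nu\sum_{|j-j(I_\nu)|\le K}\langle S_j1_{Z_\nu},1_F\rangle\lesssim K^2\Lambda\sum_E\widetilde M1_F.$$
Now apply (3.5) to $-P$, the exponent $p'$, and the sets $F,E$. By duality the single-scale constant is again $[E,F]$. Repeat with $X$ in place of $Z$ as before. Since $L^CJ^2\le e^{\varepsilon L}$, the proposition follows. ∎

## 4. Minor Arcs

For a residue class $\mathfrak t$ modulo $q'$, let $S_j^{\mathfrak t}$ and $T_j^{\mathfrak t}$ be $q'$ times the sums restricted to $t\in\mathfrak t$. For $\zeta\in\mathbb Q/\mathbb Z$, let $G^{\mathfrak t}(\zeta)$ be the mean of $e(-\zeta P(t))$ over $\mathfrak t$, and let $G=G^{\mathbb Z}$. We use
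$$|G(\zeta)|\lesssim(\operatorname{den}\zeta)^{-1/(2d)},\qquad|G(a/\mathfrak p^e)|\lesssim\mathfrak p^{-1/2}\quad(\mathfrak p\nmid a,\ e\ge1).\tag{4.1}$$
The first bound is Hua's. The second is Weil's when $e=1$. When $e\ge2$ it holds because only the roots of $P'$ modulo $\mathfrak p$ contribute.

Let $Y_j=2^{\lfloor j/10\rfloor}$. If $\log q'\le j^{3/4}$, the multiplier of $T_j^{\mathfrak t}$ is
$$\sum_{\operatorname{den}\zeta\le Y_j}G^{\mathfrak t}(\zeta)\widehat\Psi_j(\xi-\zeta)+O(2^{-cj}),\tag{4.2}$$
where $\widehat\Psi_j$ is the Fourier transform on $\mathbb Z$. The same holds for $S_j^{\mathfrak t}$ with $\Phi_j$.

This is the usual approximation [B, §5]. If $\xi$ is within $Y_j^4/D_j$ of one of the fractions, split $t$ modulo $q'\operatorname{den}\zeta$ and compare sums with integrals, at a cost $O(q'Y_j^52^{-j})$. Otherwise both sides are $O(2^{-cj})$, by Weyl's inequality and the decay of $\widehat\Psi_j$. The same decay shows that all terms but the nearest one sum to $O(2^{-j})$.

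For a set $\mathcal R$ of fractions, let $T_j^{\mathcal R}$ be convolution with $\Psi_j(x)\sum_{\zeta\in\mathcal R}G(\zeta)e(\zeta x)$. Define $S_j^{\mathcal R}$ with $\Phi_j$. The next lemma is a form of Bourgain's $\ell^2$ theory; the splitting of scales in its proof is as in [MT].

**Lemma 4.3.** *Suppose $\mathcal R$ contains all fractions with denominator at most $R_0$, and all its denominators are at most $Y_{j_*}$. Then*
$$\Big\|\sup_{j\ge j_*}|(S_j-S_j^{\mathcal R})f|\Big\|_2+\Big\|\sup_{B\subset[j_*,\infty)}\Big|\sum_{j\in B}(T_j-T_j^{\mathcal R})f\Big|\Big\|_2\lesssim R_0^{-c}\|f\|_2.$$

*Proof.* Let $\mathcal R_k$ be the set of fractions outside $\mathcal R$ with denominator in $(2^{k-1},2^k]$. By (4.2), it suffices to bound the maximal partial sums of $T_j^{\mathcal R_k}$, $j\ge10k$, by $O(k2^{-ck})$ in norm. The argument also covers $S_j^{\mathcal R_k}$, by telescoping.

Let $\eta=\operatorname{dist}(\xi,\mathcal R_k)$ and $Q=\operatorname{lcm}(1,\dots,2^k)\le3^{2^k}$. After discarding errors $O(2^{-j})$, the multipliers $m_j$ satisfy
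$$|m_j(\xi)|\lesssim2^{-ck}\min\big(D_j\eta,(D_j\eta)^{-1}\big),$$
and for $j>4^k$ they vanish unless $\eta\le1/(2Q)$. The Rademacher–Menshov inequality handles $j\le4^k$.

For $j>4^k$, let $\pi_j$ be the multiplier of the average over $Q\mathbb Z\cap[0,D_j)$. Then $\sum_{i\ge j}m_i-\pi_j\sum_{i>4^k}m_i$ obeys the same bound as $m_j$, so its square function has norm $O(2^{-ck})$. The remaining term is controlled by the Hardy–Littlewood theorem on the classes modulo $Q$. ∎

*Proof of Lemma 3.1.* For (c), use Lemma 4.3 with the fractions of denominator at most $e^{\Lambda/8}$, together with $\|\Phi_j*1_Z\|_2^2\lesssim e^{-\Lambda}|Z|$. For (a) and (b), fix an integer $R_0\le e^{CL}$ with $R_0^{-c}\le e^{-2L}$.

(a) Let $\mathcal R$ be the set of fractions with denominator at most $R_0$. Put $\mathbf f=(e(-\zeta\,\cdot)1_E)_{\zeta\in\mathcal R}$, a function with values in $\ell^2(\mathcal R)$. Then $S_j^{\mathcal R}1_E(y)$ is the inner product of $\Phi_j*\mathbf f(y)$ with a vector of norm at most $R_0$ that does not depend on $j$.

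Set $\delta=e^{-2L}/R_0$, and consider only scales $j\ge j_0$. Call $I$ *rough* if
$$\max_I|\Phi_{j(I)}*\mathbf f-\langle\mathbf f\rangle_I|>\delta,$$
where $\langle\mathbf f\rangle_I$ is the mean on $I$. The convolution has Lipschitz constant $O(R_0/|I|)$. So by (2.4), the rough intervals have total length at most $e^{CL}|E|$.

Next select the maximal intervals with $|\langle\mathbf f\rangle_I|>\delta$. Inside each selected $I$, select the maximal $I'$ with $|\langle\mathbf f\rangle_{I'}-\langle\mathbf f\rangle_I|>\delta$, and continue. By orthogonality, the selected intervals have total length at most $\delta^{-2}\|\mathbf f\|_2^2$.

Let $\mathcal F_0$ consist of the selected intervals, the rough intervals, and the children of rough intervals. If $I\notin\mathcal F_0$, then neither $I$ nor its first ancestor $I'$ in $\mathcal F_0$ is rough, and their means differ by at most $2\delta$. Thus
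$$|S_{j(I)}^{\mathcal R}1_E-S_{j(I')}^{\mathcal R}1_E|\le4e^{-2L}\quad\text{on }I.$$
If there is no such ancestor, then $|S^{\mathcal R}_{j(I)}1_E|\le2e^{-2L}$ on $I$.

Add to $\mathcal F_0$ the $2C_0$ nearest neighbours of each member. By Lemma 4.3, the resulting family satisfies the inequality in (a). Its total length is at most $e^{-2L}n|E|$ for a suitable $n\le e^{CL}$. Finally, remove the members contained in $n$ or more others. The union of their $(2C_0+1)$-fold dilates has $O(e^{-2L}|E|)$ points, so the cost is negligible.

(b) We may assume $n\ge R_0^2$. Let $Q=\operatorname{lcm}(1,\dots,R_0)$, $\mathcal R=Q^{-1}\mathbb Z/\mathbb Z$ and $j_*=n/4$. The function
$$\sigma(x)=\sum_{\zeta\in\mathcal R}G(\zeta)e(\zeta x)$$
counts the solutions of $P(t)\equiv x\pmod Q$, so it is nonnegative with mean one. Take a multiple $Q'\simeq D_{n/2}$ of $Q$, and put $g=(\sigma1_{[0,Q')}/Q')*f$. For $j>n$, pointwise,
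$$T_j^{\mathcal R}f=(Q'\Psi_j1_{Q'\mathbb Z})*g+O(Q'/D_j).$$

If $d$ is even, the contributions of the two signs of $t$ to $\Psi_j$ cancel to leading order. Then $|\Psi_j|\lesssim2^{-j}/D_j$, and the sum over $j>n$ is negligible.

If $d$ is odd, the image of $dt/t$ has density $(dx)^{-1}(1+O(|x|^{-1/d}))$. So the maximal partial sums are $O(H_1^*g+M_1g+2^{-n/2})$, where the classical operators act along the classes modulo $Q'$. The kernels $\Phi_j$ are bounded below on annuli on both sides of the origin. Hence
$$M_1g\lesssim\sup_{j\ge n/4}S_j^{\mathcal R}1_E+D_{n/4}/Q'.$$
Now use (2.3) and Lemma 4.3. ∎

For §5 we need an approximation that is uniform in a very large modulus $q$. Let $\mathfrak p^e$ exactly divide $q$. If $\mathfrak p^k$ exactly divides $P'(t)$ and $k<e/2$, call $t+\mathfrak p^{e-k}\mathbb Z$ a *local cell* at $\mathfrak p$. A *$q$-cell* is an intersection of local cells, one for each $\mathfrak p\mid q$. Distinct $q$-cells are disjoint, and $P$ is constant modulo $q$ on each.

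Let $\sigma_{\mathfrak p}(x)$ count the solutions of $P(t)\equiv x\pmod{\mathfrak p^w}$, and put
$$\mathfrak S_q(x)=\sum_{\beta}\prod_{\mathfrak p\in\beta}(\sigma_{\mathfrak p}(x)-1).$$
Here $\beta\subset\mathcal P$ ranges over sets of at most $w$ primes not dividing $q$.

**Lemma 4.4.** *If $w$ is large enough, the following hold for every modulus $q$.*

(a) *The complement of the $q$-cells has density at most $e^{-10\Lambda}$. If $q[\alpha]$ is a modulus, each $q$-cell is a union of $q[\alpha]$-cells and a set of relative density at most $e^{-10\Lambda}$.*

(b) *Let $\mathfrak t$ be a $q$-cell on which $P\equiv b\pmod q$, and let $j\ge j_0$. Then $T_j^{\mathfrak t}$ differs from convolution with $q1_{b+q\mathbb Z}\Psi_j\mathfrak S_q$ by at most $e^{-10\Lambda}$ in $\ell^2$ operator norm. The same holds for $S_j^{\mathfrak t}$ and $\Phi_j$.*

*Proof.* Factoring $P'$ over an algebraic closure of $\mathbb Q_{\mathfrak p}$ shows that $\{t:\mathfrak p^k\mid P'(t)\}$ has density $O(\mathfrak p^{-k/d})$. So each prime removes density $O(R^{-1/(2d)})$. There are at most $J+L^2$ primes, which proves (a).

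On a local cell, Taylor's formula shows that $\mathfrak p^{-e}(P(t+\mathfrak p^{e-k}z)-P(t))$ is an integer polynomial congruent to a unit times $z$ modulo $\mathfrak p$. It therefore permutes the residues modulo every power of $\mathfrak p$.

Hence $G^{\mathfrak t}(\zeta)$ vanishes unless $\zeta=\zeta'+\zeta''$ with $q\zeta'\in\mathbb Z$ and $\operatorname{den}\zeta''$ coprime to $q$. In that case it equals $e(-\zeta'b)G(\zeta'')$. The proposed kernel is the part of (4.2) in which $\operatorname{den}\zeta''$ divides some $[\beta]$. This includes all $\operatorname{den}\zeta''\le R$. By (4.1) the omitted terms sum to $O(R^{-1/(2d)}+2^{-j})$. ∎

## 5. Major Arcs

This section proves Lemma 3.4. Write $q=q_\nu$ and $\rho=\rho_\nu\ge e^{-\Lambda}$. Constants may now depend on $w$. Every progression below has at least $e^J$ terms, so (2.6) and Lemma 2.7 are available.

The plan is to delete the residue classes in which a neighbouring part of the node is thin. On each remaining class we bound the top scale from below and the lower scales from above.

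**Step 1.** We choose a scale at which neighbouring intervals look alike. Since $P$ has positive leading coefficient, there are positive integers $m_0,l_0$ such that
$$\Phi_{b+l_0}(x)\gtrsim D_b^{-1}\quad\text{for }|x-m_0D_b|\le(C_0+1)D_b.\tag{5.1}$$
For dyadic $I'$, write $I''=I'-m_0|I'|$.

Let $K_1$ be an integer of size $L^C$, to be fixed in Step 2, and take $K\gg K_1$. The scales above $i-K_1$ contribute $O(W)$ to $U$. We omit them, and may assume $i-K_1\ge j_0$.

Put $Z^*=Z_{i-K_1}$. For $I'$ of scale at least $i-K_1$, let
$$\mu^{I'}=\frac q{\rho|I'|}1_{Z^*\cap I'},\qquad\mathbf z_{I'}=\sum_{|\alpha|\le w}(\mu^{I'})^{=\alpha}\in L^2(\Omega).$$
By (3.2), $\mu^{I'}_\alpha\le2$ for $|\alpha|\le2w$. Lemma 2.7 gives $\|\mathbf z_{I'}\|_2\le L^C$. The vectors $\mathbf z_{I'}$ are the dyadic means of a Hilbert space valued function supported on $I$. So by (2.4) there is $b\in[i-K_1,i]$ with
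$$\sum_{I'\subset I,\ j(I')=b}|I'|\,\|\mathbf z_{I'}-\mathbf z_{I''}\|_2\le L^CK_1^{-1/2}|I|.\tag{5.2}$$

**Step 2.** We construct $X$. Let $\theta_0,\dots,\theta_w$ be negative powers of $L$, with $\theta_k\le\theta_{k-1}/2$. For $I'\subset I$ of scale $b$, write $\mu=\mu^{I'}$ and $\mu''=\mu^{I''}$. Define
$$X\cap I'=\{x\in Z^*\cap I':\ \mu''_\alpha(x)<\theta_{|\alpha|}\text{ for some }|\alpha|\le w\}.$$
Let $\mathcal M_\alpha\subset\Omega$ be the set of $x$ for which $\alpha$ is minimal with this property. It depends only on $x$ modulo $[\alpha]$. Put $N_k=\sum_{|\alpha|=k}1_{\mathcal M_\alpha}$, so that $N_0\le1$.

If $x\in\mathcal M_\alpha$, $|\alpha|=k$ and $\mathfrak p\in\alpha$, then
$$\theta_{k-1}/2\le\mu''_{\alpha\setminus\{\mathfrak p\}}(x)-\mu''_\alpha(x)=-\sum_{\mathfrak p\in\beta\subset\alpha}(\mu'')^{=\beta}(x).$$
So $\alpha$ is a union of $k$ sets $\beta$ with $|(\mu'')^{=\beta}(x)|\ge2^{-k}\theta_{k-1}$. Therefore
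$$N_k\le\Big(4^k\theta_{k-1}^{-2}\sum_{|\beta|\le w}|(\mu'')^{=\beta}|^2\Big)^k.$$
Lemma 2.7, with random signs $c_\beta$, bounds the $L^{4k}$ norm of this square function. Thus
$$\|N_k\|_2\le(L^C/\theta_{k-1})^{2k}.$$

Let $\Delta^2=\sum_{|\beta|\le w}|\mu^{=\beta}-(\mu'')^{=\beta}|^2$, so that $\|\Delta\|_2=\|\mathbf z_{I'}-\mathbf z_{I''}\|_2$. On $\mathcal M_\alpha$ we have $\mu_\alpha\le\theta_{|\alpha|}+2^w\Delta$. Hence
$$\mu(X)\le\sum_\alpha\mathbb E_\Omega\,\mu_\alpha1_{\mathcal M_\alpha}\le\sum_{k\le w}\big(\theta_k+2^w\|\Delta\|_2\big)\|N_k\|_2.$$
Choose $\theta_0,\theta_1,\dots,\theta_w$ in turn sufficiently small, and then $K_1$ sufficiently large. All are fixed powers of $L$. Summing over $I'$ with (5.2) gives $|X|\le L^{-3}\mathfrak m$.

**Step 3.** We reduce to a well distributed test set. Fix $I'\subset I$ of scale $b$ and a $q$-cell $\mathfrak t$. Let $U^{\mathfrak t}$ be formed like $U$, but from $f1_{I'}$ and the operators $S_j^{\mathfrak t}$ or $T_j^{\mathfrak t}$ with $j\le i-K_1$. Put
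$$W^{\mathfrak t}=S^{\mathfrak t}_{b+l_0}1_{Z^*\cap I''}.$$
Then $U^{\mathfrak t}\lesssim n\le e^\Lambda$, and $U^{\mathfrak t}$ is supported in one class modulo $q$ inside $V=(2C_0+1)I'$.

It suffices to show that the set
$$Y=\{U^{\mathfrak t}>\tfrac12KW^{\mathfrak t}+e^{-3\Lambda}\}\quad\text{satisfies}\quad|Y|\le e^{-4\Lambda}D_b/q.\tag{5.3}$$
Indeed, this gives $\|(U^{\mathfrak t}-\frac12KW^{\mathfrak t})_+\|_1\lesssim e^{-3\Lambda}D_b/q$. Sum over the cells, weighted by their densities, and then over $I'$. The corresponding sum of the $W^{\mathfrak t}$ is at most $W$. By Lemma 4.4(a), the integers $t$ outside all cells contribute $O(ne^{-10\Lambda}|I|/q)$ in $\ell^1$. The lemma follows.

Suppose that (5.3) fails. Among all $|\alpha|\le2w$ and all classes modulo $q[\alpha]$, maximize $J^{-|\alpha|/6}$ times the density of $Y$ on the intersection of $V$ with the class. This device is familiar from [GLMWZ].

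Let $\tilde q=q[\alpha]$, and let $Y'$ be the part of $Y$ in the chosen class. Since $J^w\ge e^{30\Lambda}$, we have $|\alpha|\le w$. Also $|Y'|\ge e^{-4\Lambda}D_b/\tilde q$. By maximality, the probability measure $\upsilon=1_{Y'}/|Y'|$ satisfies
$$\upsilon_\beta\le J^{|\beta|/6}\qquad(|\beta|\le w,\ \beta\cap\alpha=\emptyset).\tag{5.4}$$

Split $\mathfrak t$ into $\tilde q$-cells $\mathfrak u$. The leftover set contributes $O(ne^{-10\Lambda})$ pointwise to $U^{\mathfrak t}$. For $y\in Y'$ and $t\in\mathfrak u$, the point $y-P(t)$ lies in a single class $\mathfrak a$ modulo $\tilde q$.

If $\mu''_\alpha<\theta_{|\alpha|}$ on $\mathfrak a$, then $Z^*\cap I'\cap\mathfrak a\subset X$. So $U^{\mathfrak u}=0$ on $Y'$, while $W^{\mathfrak u}\ge0$. For every other cell we prove
$$\mathbb E_{Y'}W^{\mathfrak u}\gtrsim\theta_w\rho,\qquad\mathbb E_{Y'}U^{\mathfrak u}\le L^C\rho.\tag{5.5}$$
If $K$ is a large enough power of $L$, summing these bounds over $\mathfrak u$ contradicts $Y'\subset Y$.

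In proving (5.5) we may replace every operator by its approximation from Lemma 4.4(b). There are at most $n$ scales in the second form of $U$, and $\sum_{\mathcal F}1_I\le n$ in the first. So the total error has $\ell^2$ norm $O(ne^{-10\Lambda}(D_b/\tilde q)^{1/2})$, and its mean on $Y'$ is $O(e^{-7\Lambda})$.

Write $\mathfrak S=\mathfrak S_{\tilde q}$, and define $\mathsf Ah(y)=\mathbb E_th(y-P(t))$ on $\Omega$. For any measure $\lambda$, using (4.1),
$$\mathfrak S*\lambda=\sum_{|\beta|\le w}\mathsf A\lambda^{=\beta},\qquad\|\mathsf A\lambda^{=\beta}\|_2^2\le\|\lambda^{=\beta}\|_2^2\prod_{\mathfrak p\in\beta}\frac C{\mathfrak p}.\tag{5.6}$$

**Step 4.** We prove the lower bound in (5.5). Let $\lambda=[\alpha]\mu''1_{\mathfrak a}$. It has mass at least $\theta_w$, and $\lambda_\beta\le2$ for $|\beta|\le w$. We must bound from below
$$\rho\sum_{x,y}\upsilon(y)\lambda(x)\,\Phi_{b+l_0}(y-x)\,\mathfrak S(y-x)\,D_b.$$
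By (5.1), the term $\beta=\emptyset$ of $\mathfrak S$ contributes at least $c\theta_w\rho$.

For the other terms, write $D_b\Phi_{b+l_0}(y-x)$ as a Fourier integral of the functions $e(\xi y)e(-\xi x)$, with bounded total mass. Absorb these phases into $\upsilon$ and $\lambda$. By Lemma 2.7 and (5.4), uniformly in $\xi$,
$$\sum_{|\beta|=k}\|\lambda^{=\beta}\|_2^2\le L^C,\qquad\sum_{|\beta|=k}\|\upsilon^{=\beta}\|_2^2\le L^CJ^{k/3}.$$
All primes in $\mathcal P$ exceed $J$. So (5.6) and Cauchy–Schwarz bound the terms with $\beta\ne\emptyset$ by
$$\rho L^C\sum_{k=1}^wJ^{-k/2+k/6}.$$
This is $o(\theta_w\rho)$, because $J$ is exponential in $L$.

**Step 5.** We prove the upper bound in (5.5). First, every finitely supported complex measure $\lambda$ satisfies
$$\|\mathfrak S*\lambda\|_{L^m(\Omega)}\le L^C\max_{|\beta|\le w}\|\lambda_\beta\|_\infty.\tag{5.7}$$
To see this, normalize the maximum to be $1$, so that $|\lambda^{=\beta}|\le2^w$. Fix the coordinates in a set $\gamma$. In those coordinates $\mathsf A$ is an average, and in the others (5.6) applies. Thus
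$$\Big\|\sum_{\beta\supset\gamma,\ |\beta|\le w}\mathsf A\lambda^{=\beta}(x_\gamma,\cdot)\Big\|_2^2\le4^w\prod_{\mathfrak p\in\mathcal P}\Big(1+\frac C{\mathfrak p}\Big)\lesssim1,$$
since $\mathcal P\subset(J,J^w]$. Theorem C gives (5.7).

On the class containing $Y'$, each function under the supremum defining $U^{\mathfrak u}$ now has the form $\rho\,(\mathfrak S*\lambda^y)(y)$. Here $\lambda^y(x)$ is
$$\frac{\tilde q}\rho\,\Phi_{j(I_1)}(y-x)\,(f1_{Z_{j(I_1)}\cap I_1\cap\mathfrak a})(x)\qquad\text{or}\qquad\frac{\tilde q}\rho\sum_{j\in B}\Psi_j(y-x)\,(f1_{Z_j\cap I'\cap\mathfrak a})(x).$$
For real $z$, put $\chi(z)=\max_{|\beta|\le w}\|\lambda^z_\beta\|_\infty$. We claim that, summing over all $I_1$ or all $B$,
$$\sum\int_{\mathbb R}\chi(z)^m\,dz\le e^{CL}(Cm)^mD_b.\tag{5.8}$$

In the first case, (3.2) gives $\chi\lesssim1_{(2C_0+1)I_1}$, and $\sum|I_1|\le nD_b$.

In the second case, fix $B$, $\beta$ and a class modulo $[\beta]$. By (3.2), the restrictions of
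$$\frac{\tilde q[\beta]}{2\rho}1_{Z_j\cap I'\cap\mathfrak a}$$
to this class satisfy the hypotheses of Lemma 2.5. There are at most $n^2R^C\le e^{CL}$ such choices. This proves (5.8).

Divide $V$ into intervals $V'$ of length $2^{j_0}$. For $y,z\in V'$, replacing $\lambda^y$ by $\lambda^z$ changes $\rho\,(\mathfrak S*\lambda^y)(y)$ by
$$O\Big(\|\mathfrak S\|_\infty\sum_{j\ge j_0}2^{j_0}D_j^{-1}\Big)=O(R^C2^{-j_0}),$$
which is less than $\rho$. In each $V'$, choose $z$ at which $\sum\chi(z)^m$ is at most its mean over $V'$.

Apply (2.6) and (5.7) on each $V'$, and bound the supremum by the $\ell^m$ sum. With (5.8), this gives
$$\sum_{y\in Y'}(U^{\mathfrak u}(y)-\rho)_+^m\le e^{CL}(L^C\rho)^m\,D_b/\tilde q.$$
Since $|Y'|\ge e^{-4\Lambda}D_b/\tilde q$ and $m\simeq L$, Hölder's inequality yields $\mathbb E_{Y'}U^{\mathfrak u}\le L^C\rho$. This proves (5.5), and with it Lemma 3.4 and Theorem 1.1. ∎
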